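\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}\def\P{\mathbb{P}}\def\Gm{\mathbb{G}_m}
\def\cF{\mathcal{F}}\def\cL{\mathcal{L}}\def\cB{\mathcal{B}}\def\cO{\mathcal{O}}
\def\Hom{\operatorname{Hom}}\def\End{\operatorname{End}}\def\Aut{\operatorname{Aut}}
\def\Tr{\operatorname{Tr}}\def\Fr{\operatorname{Frob}}
\newenvironment{proof}[1]{\noindent{\bf Proof#1: }}{\hfill$\Box$\medskip}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\numberwithin{equation}{section}

\title{Point counts for rigid local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every tame, quasi-unipotent rigid local system on the punctured line occurs in the cohomology of a cyclic cover of a pencil of determinantal hypersurfaces, attached directly to its local data. Over finite fields this gives closed formulas for its Frobenius traces, up to a normalizing constant.
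\end{abstract}

\section{Introduction}
Hypergeometric functions are determined by their behaviour at the singular points. Local systems with this property are called rigid, and Katz \cite{rls} showed that all of them can be reduced to rank one by a chain of twists and middle convolutions. The hypergeometric ones form a single series in a much larger collection.

For that series much more is available than an algorithm. The traces of Frobenius are the finite hypergeometric functions of Greene \cite{greene} and Katz \cite{esde}, which can be written down at once from the parameters. Beukers, Cohen and Mellit \cite{bcm} showed that, when the parameters are defined over $\Q$, these sums make sense for all admissible $q$ and count points on a pencil of hypersurfaces. Their result has been extended within the hypergeometric world in \cite{kv,abd,ag}. For a general rigid local system, Katz's algorithm gives an iterated sum or integral whose shape depends on the chain of reductions; see \cite[Ch.~8]{rls} and \cite{oshima}. In this paper we give a pencil and a closed formula for all of them, without reference to such a chain.

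We first fix notation. Let $k$ be $\C$ or $\overline{\F}_p$, let $s_1,\ldots,s_r$ be distinct points of $\P^1(k)$ and let $U$ be their complement. Let $\cF$ be an irreducible local system of rank $n$ on $U$. In characteristic $p$ this means a tamely ramified lisse $\overline{\Q}_\ell$-sheaf, and we identify $\overline{\Q}_\ell$ with $\C$. We assume that the eigenvalues of the local monodromy $A_i$ at $s_i$ are roots of unity. Write the minimal polynomial of $A_i$ as $\prod_j(X-e^{2\pi\sqrt{-1}\alpha_{ij}})$, with the factors in any order, and define positive integers $m_{ij}$ by
$$m_{i1}+\cdots+m_{ij}=\dim\ker\prod_{l\le j}\bigl(A_i-e^{2\pi\sqrt{-1}\alpha_{il}}\bigr).$$
If $\alpha_{ij}\in\Q/\Z$ is the $h$-th occurrence of its value in the list at $s_i$, then $m_{ij}$ is the number of Jordan blocks of size at least $h$ with that eigenvalue. We call the $\alpha_{ij}$ the {\it exponents} and $\mathbf m=(m_{ij})$ the {\it type} of $\cF$. Taking determinants gives $\sum m_{ij}\alpha_{ij}=0$ in $\Q/\Z$. We assume throughout that $\cF$ is {\it rigid}, that is,
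\begin{equation}\label{rigid}
\sum_{i=1}^r\Bigl(n^2-\sum_jm_{ij}^2\Bigr)=2n^2-2.
\end{equation}

A {\it parabolic bundle} of type $\mathbf m$ is a vector bundle of rank $n$ on $\P^1$ together with a decreasing flag in its fibre at each $s_i$, whose successive quotients have dimensions $m_{i1},m_{i2},\ldots$. Morphisms are required to respect the flags. By a theorem of Crawley-Boevey, recalled in Section \ref{basic}, there is exactly one indecomposable parabolic bundle $E_d$ of type $\mathbf m$ in each degree $d$. For example, $E_0$ is the unique indecomposable configuration of $r$ flags of this type in $k^n$. We put $e_d=\dim\End(E_d)$.

Choose bases in the quotients of all flags. For $\varphi\in\Hom(E_0,E_d)$ let $f_{ij}(\varphi)$ be the determinant of $\varphi$ on the $j$-th quotient at $s_i$. This is a form of degree $m_{ij}$ on the vector space $\Hom(E_0,E_d)$. The determinant of $\varphi$ itself is a binary form of degree $d$, and its value at $s_i$ is a fixed non-zero multiple of $\prod_jf_{ij}(\varphi)$.

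\begin{definition}\label{variety}
Let $d\ge0$. We denote by $V^{(d)}$ the open subset of the projective space $\P(\Hom(E_0,E_d))$ on which no $f_{ij}$ vanishes. For an effective divisor $D$ of degree $d$ on $U$ we put
$$V_D=\{\varphi\in V^{(d)}:\ \operatorname{div}(\det\varphi)=D\}.$$
We denote by $\cL$ the rank one Kummer local system $\prod_{i,j}f_{ij}^{\alpha_{ij}}$ on $V^{(d)}$.
\end{definition}

For $d=1$ the varieties $V_t$, $t\in U$, are the members of the pencil of degree $n$ hypersurfaces
$$\det\varphi(t)=0,$$
with the base locus removed. The member at $s_i$ splits into factors of degrees $m_{i1},m_{i2},\ldots$. The pencil depends only on the points and the type. The exponents enter through $\cL$, whose cohomology is an eigenspace in the cohomology of a cyclic cover. Our main theorem is the following.

\begin{theorem}\label{main}
Let $w=n+e_0+e_1-3$. For every $t\in U$ we have $H^i_c(V_t,\cL)=0$ when $i\ne w$. The spaces $H^w_c(V_t,\cL)$ form a local system on $U$ which is isomorphic to $\cF$.
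\end{theorem}

No genericity is asked of the exponents and Jordan blocks are allowed. There are no boundary terms, and no subquotient has to be taken.

We turn to finite fields. Fix an injective character $\omega:\overline{\F}_p^\times\to\C^\times$. If $(q-1)\alpha\in\Z$, then the exponent $\alpha$ at $s_i$ refers to the Kummer sheaf with trace function $\omega(u)^{(q-1)\alpha}$, where $u$ is a local coordinate at $s_i$. Suppose that the $s_i$ are $\F_q$-rational and that $\cF$ is defined over $\F_q$. After a constant twist we may assume that $\det\cF$ has finite order. For a divisor $D=\sum d_x\,x\ge0$ on $U$, defined over $\F_q$, put
$$a(D)=\prod_x\Tr(\Fr_x|\operatorname{Sym}^{d_x}\cF).$$
These are the coefficients of the $L$-function of $\cF$. In particular $a(t)$ is the trace of Frobenius at $t\in U(\F_q)$.

\begin{theorem}\label{count}
Suppose that $(q-1)\alpha_{ij}\in\Z$ for all $i,j$, and let $w_d=d(n-1)+e_0+e_d-2$. Then there is a constant $\epsilon_d$ of absolute value $1$ such that, for all $D$ of degree $d$,
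$$\sum_{\varphi\in V_D(\F_q)}\ \prod_{i,j}\omega(f_{ij}(\varphi))^{(q-1)\alpha_{ij}}=\epsilon_d\,q^{w_d/2}\,a(D).$$
\end{theorem}

As in \cite{bcm}, we would like to drop the congruence condition on $q$. When $\cF$ is defined over $\F_q$, multiplication by $q$ permutes the exponents at $s_i$ and preserves the Jordan type. Let $\sigma_i$ be the permutation of the indices $j$ which sends the $h$-th occurrence of $\alpha$ to the $h$-th occurrence of $q\alpha$. A cycle of $\sigma_i$ of length $\nu$ through $j$ gives the group $GL_{m_{ij}}(\F_{q^\nu})$, with its character $\omega(\det)^{(q^\nu-1)\alpha_{ij}}$. The product over the cycles is a twisted Levi subgroup of $GL_n(\F_q)$ with a linear character. Let $R_i$ be the virtual character of $GL_n(\F_q)$ obtained from it by Deligne--Lusztig induction. When $\sigma_i=1$ this is ordinary parabolic induction.

\begin{theorem}\label{allq}
Let $\cF$ be defined over $\F_q$, with no condition on the exponents, and let $h\ge0$. There is a constant $\epsilon$ of absolute value $1$ such that, for all $D$ of degree $d=hn$,
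$$\frac1{|GL_n(\F_q)|}\sum_{\varphi}R_1(\varphi(s_1))\cdots R_r(\varphi(s_r))=\epsilon\,q^{d(n-1)/2}\,a(D).$$
Here $\varphi$ runs over all $n\times n$ matrices of binary forms of degree $h$ over $\F_q$ whose determinant has divisor $D$. They are evaluated at fixed vectors in $\F_q^2$ representing the $s_i$.
\end{theorem}

This formula involves only the character table of $GL_n(\F_q)$. It needs neither the bundles $E_d$ nor an ordering of the exponents. To obtain the single traces $a(t)$, one takes $D=t+D'$ with $D'$ fixed and uses that $a$ is multiplicative on disjoint divisors.

Here is what Theorem \ref{main} gives in the classical case.

\begin{corollary}
Let $n\ge2$ and let $\cF$ be irreducible hypergeometric, with exponents $\beta_j$ at $0$, exponents $-\alpha_j$ at $\infty$ and a pseudo-reflection at $1$. Then $\cF$ is the cohomology in degree $n-1$ of the pencil
$$(x_1-u)\cdots(x_n-u)=t\,x_1\cdots x_n$$
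in $\P^n$, minus its base locus, with coefficients in $\prod_j(x_j-u)^{\beta_j}x_j^{-\alpha_j}u^{\alpha_j-\beta_j}$.
\end{corollary}

\begin{proof}{}
The type is $(1,\ldots,1)$ at $0$ and $\infty$, and $(n-1,1)$ at $1$. Take $E_0=\cO^n$ and $E_1=\cO(1)\oplus\cO^{n-1}$. At $0$ use the lower triangular flag in both. At $\infty$ use the upper triangular flag, with the basis of $E_1$ taken in the order $2,\ldots,n,1$. At $1$ use the line through $(1,\ldots,1)$. The conditions at $0$ and $\infty$ force an endomorphism to be diagonal, and the condition at $1$ then makes it scalar. So both bundles are indecomposable and $e_0=e_1=1$. The same conditions show that the morphisms $E_0\to E_1$ are
$$\varphi(z)=\begin{pmatrix}u-x_1&&&x_1z\\x_2&u-x_2\\&\ddots&\ddots\\&&x_n&u-x_n\end{pmatrix}.$$
The forms $f_{ij}$ are the $u-x_j$ at $0$ and the $x_j$ at $\infty$. At $1$ they are $u$ and a form of degree $n-1$, whose exponent is $0$. Now apply Theorem \ref{main}, with a suitable ordering of the exponents.
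\end{proof}

The substitution $y_j=1-u/x_j$ turns this into Euler's integral. An example with $e_1>1$ is worked out in the last section.

Our method is that of rigid automorphic data, due to Heinloth, Ng\^o and Yun \cite{hny,yun}: an automorphic form which lives on a single bundle in each degree has explicit Hecke eigenvalues. Kamgarpour and Yi \cite{ky} carried this out for hypergeometric sheaves. The remark that equivariant functions live on indecomposable parabolic bundles is, in rank two and for generic exponents, part of an argument of Arinkin reported in \cite{comptage}. For generic exponents, the case $D=0$ of Theorem \ref{allq} is a tensor product multiplicity computed by Hausel, Letellier and Rodriguez Villegas \cite{hlr}. F\ae rgeman \cite{faergeman} used geometric Langlands theory to prove that rigid $G$-local systems are motivic. The point of the present paper is that Crawley-Boevey's theorems single out the bundle for every rigid $\cF$, generic or not. As far as we know, the three theorems above have not been stated in this generality.

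We also say what is not achieved. The generalized Hodge conjecture predicts a variety whose dimension equals the Hodge level of $\cF$; see \cite{rrv} for the hypergeometric case. Our varieties are in general larger, and that question remains open. We do not treat wild ramification, and we determine the constants $\epsilon$ only in absolute value.

\section{Parabolic bundles, basic properties}\label{basic}
A type $\mathbf m'$, in which we now allow zeros, defines a vector in the root lattice of a star-shaped graph with $r$ arms. One puts the rank at the centre and the dimensions of the subspaces of the $i$-th flag along the $i$-th arm. We call $\mathbf m'$ a root, or a real root, if this vector is one for the corresponding Kac--Moody algebra. We use the following two results.

\begin{theorem}[Crawley-Boevey \cite{cb2}]\label{kac}
Over an algebraically closed field, an indecomposable parabolic bundle of type $\mathbf m'$ and degree $d$ exists if and only if $\mathbf m'$ is a root. For a real root it is unique up to isomorphism.
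\end{theorem}

\begin{theorem}[Crawley-Boevey \cite{cb1}]\label{ds}
Let $A_1,\ldots,A_r$ be an irreducible tuple of complex matrices with product $1$, type $\mathbf m$ and exponents $\alpha_{ij}$, which satisfies {\rm(\ref{rigid})}. Then $\mathbf m$ is a real root. Moreover it is not a sum of two or more positive roots $\mathbf m'$ which all satisfy $\sum m'_{ij}\alpha_{ij}=0$ in $\Q/\Z$.
\end{theorem}

Theorem \ref{ds} applies to $\cF$ in characteristic $p$ as well, because the tame fundamental group of $U$ is topologically generated by compatible generators of inertia groups with product $1$. So the bundles $E_d$ exist. The algebra $\End(E_d)$ is local, hence $\Aut(E_d)$ is the product of the scalars and a connected unipotent group of dimension $e_d-1$.

By Kac's theorem \cite{kac}, the star-shaped quiver with inward arrows has an indecomposable representation belonging to the root $\mathbf m$. Its maps are injective, since otherwise a summand supported on one arm would split off. It is therefore a configuration of flags. By uniqueness, $E_0$ has the trivial underlying bundle and $E_{hn}=E_0\otimes\cO(h)$.

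A {\it frame} of a parabolic bundle is a choice of generator for the determinant of each quotient of each flag. The torus $T=\prod_{i,j}\Gm$ acts simply transitively on the frames. A morphism $\varphi$ of framed bundles which is invertible at the $s_i$ has a point $f(\varphi)=(f_{ij}(\varphi))$ in $T$. Let $\cL_T$ be the Kummer local system on $T$ with exponents $\alpha_{ij}$, so that $\cL$ comes from $f^*\cL_T$.

\begin{lemma}\label{torus}
Let $E$ be a decomposable parabolic bundle of type $\mathbf m$ over an algebraically closed field. Then $\Aut(E)$ contains a subgroup $\Gm$ on which $f^*\cL_T$ is non-trivial.
\end{lemma}

\begin{proof}{}
The types of the indecomposable summands of $E$ are roots with sum $\mathbf m$. By Theorem \ref{ds} one of them has $\sum m'_{ij}\alpha_{ij}\ne0$. Take the scalars acting on that summand.
\end{proof}

In the rest of this section, and in the next, we assume that the $s_i$ are $\F_q$-rational and that $(q-1)\alpha_{ij}\in\Z$. We write
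$$\chi_{ij}=\omega^{(q-1)\alpha_{ij}},\qquad\chi(\varphi)=\prod_{i,j}\chi_{ij}(f_{ij}(\varphi)).$$
The bundle $E_d$ is isomorphic to its Frobenius conjugate and has a connected automorphism group. By Lang's theorem it has exactly one form over $\F_q$, which we also call $E_d$. It has $(q-1)q^{e_d-1}$ automorphisms over $\F_q$.

\begin{lemma}\label{support}
Let $E$ be a parabolic bundle of type $\mathbf m$ and degree $d$ over $\F_q$. If $\chi$ is trivial on its group of $\F_q$-automorphisms, then $E\cong E_d$.
\end{lemma}

\begin{proof}{}
Decompose $E$ into summands which are indecomposable over $\F_q$, and let $E'$ be one of them. The local algebra $\End(E')$ contains a copy of its residue field $\F_{q^\nu}$. Over $\overline{\F}_q$ the bundle $E'$ splits into $\nu$ conjugate indecomposables of a common type $\mathbf m'$. An element $x\in\F_{q^\nu}^\times$, acting on $E'$ alone, has $f_{ij}(x)=N(x)^{m'_{ij}}$, where $N$ is the norm to $\F_q$. The norm is surjective, so our assumption gives $\sum m'_{ij}\alpha_{ij}=0$. This holds for every geometric summand of $E$. By Theorem \ref{ds} there is only one.
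\end{proof}

\section{Frobenius traces}\label{traces}
Let $K$ be the function field of $\P^1$ over $\F_q$, let $\mathbb A$ be its ring of adeles and $\mathbb O$ the subring of integral adeles. Uniformizers correspond to geometric Frobenius elements.

\begin{theorem}[L.~Lafforgue \cite{lafforgue}]\label{laff}
An irreducible lisse sheaf of rank $n$ on $U/\F_q$, with determinant of finite order, is pure of weight $0$. There is a cuspidal automorphic representation $\pi$ of $GL_n(\mathbb A)$, tempered at every place, which corresponds to it at every place under the local Langlands correspondence.
\end{theorem}

We apply this to $\cF$.

\begin{proposition}\label{form}
There is a non-zero function $\Phi$ on the framed parabolic bundles of type $\mathbf m$ over $\F_q$ with the following properties.
\begin{enumerate}
\item If $\varphi:E'\to E$ is an isomorphism of parabolic bundles, then $\Phi(E)=\chi(\varphi)\Phi(E')$.
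\item For every effective divisor $D$ of degree $d$ on $U$,
$$\sum_{E'\subset E}\Phi(E')=q^{d(n-1)/2}a(D)\Phi(E),\qquad
\sum_{E''\supset E}\Phi(E'')=q^{d(n-1)/2}\,\overline{a(D)}\,\Phi(E).$$
The sums are over the inclusions of rank $n$ bundles whose determinant has divisor $D$. The flags and frames are inherited from $E$.
\end{enumerate}
\end{proposition}

\begin{proof}{}
We begin at the place $s_i$. The characters of inertia which occur there have order dividing $q-1$. So the Frobenius-semisimple Weil--Deligne representation is a sum of special representations twisted by tame characters $\mu$, one for each Jordan block. Hence $\pi_{s_i}$ is induced from the corresponding twisted Steinberg representations.

For a block with exponent $\alpha$, the restriction of $\mu$ to the units is $\omega^{-(q-1)\alpha}$. To check the sign, take the sheaf with trace function $\omega(z)^{(q-1)\alpha}$ on $\Gm$, and apply the product formula to a function $(z-t)/(z-t')$.

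The vectors of $\pi_{s_i}$ fixed by the first congruence subgroup therefore form the representation of $GL_n(\F_q)$ which is parabolically induced from finite Steinberg representations, with these twists. We compute its inner product with the representation induced from $\prod_j\chi_{ij}^{-1}(\det)$ on $\prod_jGL_{m_{ij}}(\F_q)$. This is a product over the distinct eigenvalues of $A_i$, and each factor is an inner product in the ring of symmetric functions, see \cite{zelevinsky}. The Steinberg representations give the elementary symmetric function of the partition $\lambda$ formed by the Jordan blocks. The linear characters give the complete symmetric function of the partition formed by the relevant $m_{ij}$, which is the transpose of $\lambda$. The inner product of these two functions is $1$. By Frobenius reciprocity, $\pi_{s_i}$ has a non-zero vector on which the parahoric subgroup of type $(m_{i1},m_{i2},\ldots)$ acts through $\prod_j\chi_{ij}^{-1}(\det)$.

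Take these vectors at the $s_i$ and spherical vectors elsewhere. We obtain a non-zero function $\Phi$ on $GL_n(K)\backslash GL_n(\mathbb A)$. To $g\in GL_n(\mathbb A)$ attach the bundle $E_g$ given by the lattice $g\mathbb O^n$, with the flags and frames coming from the standard basis. Every framed bundle arises in this way. An isomorphism $E_{g'}\to E_g$ is an element $\varphi\in GL_n(K)$ with $\varphi g'=g\kappa$, where $\kappa\in GL_n(\mathbb O)$ is parahoric at the $s_i$. The $f_{ij}(\varphi)$ are the determinants of the diagonal blocks of the reductions of $\kappa$. So $\Phi(g')=\chi(\varphi)^{-1}\Phi(g)$, which is the first property.

At a closed point $x$ of $U$, summation over the sublattices of colength $m$ acts on the spherical vector by $q^{m\deg(x)(n-1)/2}$ times the $m$-th complete symmetric function of the Satake parameters. This is Tamagawa's formula. For superlattices the parameters are replaced by their inverses, which are their complex conjugates. This gives the second property.
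\end{proof}

\begin{proof}{ of Theorem \ref{count}}
By the first property and Lemma \ref{support}, $\Phi$ vanishes on every bundle which is not isomorphic to some $E_b$. Put $v_b=\Phi(E_b)$, and let $N_b=(q-1)q^{e_b-1}$ be the number of automorphisms of $E_b$. For $D$ of degree $d$ let $S_b(D)$ be the sum of $\chi(\varphi)$ over the morphisms $\varphi:E_b\to E_{b+d}$ whose determinant has divisor $D$.

A subsheaf $E'\subset E_{b+d}$ isomorphic to $E_b$ is the image of $N_b$ such morphisms, and for each of them $\Phi(E')=\chi(\varphi)v_b$. The same reasoning applies to sheaves containing $E_b$. The second property now reads
\begin{align}
S_b(D)\,v_b&=N_b\,q^{d(n-1)/2}\,a(D)\,v_{b+d},\label{down}\\
\overline{S_b(D)}\,v_{b+d}&=N_{b+d}\,q^{d(n-1)/2}\,\overline{a(D)}\,v_b.\label{up}
\end{align}

We claim that no $v_b$ is zero. Since $\cF$ is geometrically irreducible and pure of weight $0$, Deligne's theorem \cite{weil2} gives
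\begin{equation}\label{moment}
\sum_{t\in U(\F_{q^d})}|\Tr(\Fr_t|\cF)|^2=q^d+O(q^{d/2}).
\end{equation}
Points from proper subfields contribute $O(q^{d/2})$. So for every large $d$ there is a closed point $D$ of degree $d$ with $a(D)\ne0$. For such $d$, the equations (\ref{down}) and (\ref{up}) show that $v_b$ and $v_{b+d}$ vanish together. As $\Phi\ne0$, the claim follows.

By (\ref{down}), $S_0(D)$ is $a(D)$ times a constant which depends only on $d$. Multiplying (\ref{down}) by (\ref{up}) we find
$$|S_0(D)|^2=N_0N_d\,q^{d(n-1)}|a(D)|^2=(q-1)^2q^{w_d}|a(D)|^2.$$
The sum in the theorem equals $S_0(D)/(q-1)$, and the result follows.
\end{proof}

\section{Proof of the main theorem}\label{proofmain}
Point counts only see alternating sums of cohomology groups. To separate the degrees we prove purity, following the argument of \cite{hny}. Keep the assumptions of Section \ref{traces}. Let $U^{(d)}$ be the $d$-th symmetric power of $U$, let $\delta:V^{(d)}\to U^{(d)}$ be the map $\varphi\mapsto\operatorname{div}(\det\varphi)$, and put $C_d=R\delta_!\cL$.

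\begin{proposition}\label{pure}
The complex $C_d$ is pure of weight $0$.
\end{proposition}

\begin{proof}{}
Let $\cB_d$ be the stack of framed parabolic bundles of type $\mathbf m$ and degree $d$. All assertions below can be checked on open substacks of finite type, and weights are tested on smooth charts. Let $\cB_d^\circ$ be the locally closed substack of bundles isomorphic to $E_d$. It is the smooth stack $[T/\Aut(E_d)]$, the map being given by $f(\varphi)$ for an isomorphism $\varphi$ from $E_d$.

Call a complex $M$ on $\cB_d$, or on $\cB_d\times U^{(d)}$, {\it equivariant} if its pull-back under the action of $T$ is isomorphic to $\cL_T\boxtimes M$. Here we let $T$ act so that it multiplies $f(\varphi)$. An equivariant complex has zero stalks outside $\cB_d^\circ$. Indeed, let $E$ be decomposable and take the group $\Gm\subset\Aut(E)$ of Lemma \ref{torus}. Its image in $T$ moves $E$ in a constant family of framed bundles. The pull-back of $M$ to $\Gm$ is thus constant, and it is also the stalk at $E$ tensored with a non-trivial Kummer sheaf. So the stalk is zero.

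The sheaf $f^*\cL_T$ is trivial on $\Aut(E_0)$, so $\cL_T$ descends to $\cB_0^\circ$. Let $\iota$ be the inclusion of $\cB_0^\circ$ in $\cB_0$. Both $\iota_!\cL_T$ and $R\iota_*\cL_T$ are equivariant, hence they are equal. The first has weights $\le0$ and the second has weights $\ge0$. So $\iota_!\cL_T$ is pure of weight $0$.

Consider the stack of inclusions $E'\subset E$ with $E\in\cB_d$ and with $E/E'$ of length $d$, supported on $U$. The map to $\cB_0$ given by $E'$ is smooth, and the map to $\cB_d\times U^{(d)}$ is projective. Pull $\iota_!\cL_T$ back along the first map and push it forward along the second. The resulting complex $M$ is pure of weight $0$ and equivariant. It therefore vanishes outside $\cB_d^\circ\times U^{(d)}$. That substack is closed in an open one, so the restriction of $M$ to it is still pure. So is its pull-back to the smooth chart $T\times U^{(d)}$.

This pull-back is $\cL_T\boxtimes C'$, where, by base change, $C'$ is the direct image with compact supports of $\cL$ on the space of subsheaves of $E_d$ isomorphic to $E_0$. Hence $C'$ is pure of weight $0$. Finally $V^{(d)}$ is a torsor over that space under the unipotent group $\Aut(E_0)/\Gm$. So $C_d=C'[2-2e_0](1-e_0)$, which has the same weight.
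\end{proof}

Let $\cF^{(d)}$ be the sheaf on $U^{(d)}$ of symmetric tensors in the direct image of $\cF\boxtimes\cdots\boxtimes\cF$. Its trace function is $a(D)$. It is pure of weight $0$, and $\cF^{(d)}[d]$ is a geometrically irreducible perverse sheaf, see \cite{laumon1}.

\begin{proposition}\label{sheaf}
Up to a constant twist of weight $w_d$ we have $C_d\cong\cF^{(d)}[-w_d]$.
\end{proposition}

\begin{proof}{}
Apply Theorem \ref{count} over every extension of $\F_q$. It shows that $C_d\boxtimes\cF^{(d)}$ and $\cF^{(d)}\boxtimes C_d$ have the same trace function over every such field. So they have the same class in the Grothendieck group of perverse sheaves \cite[Thm 1.1.2]{laumon2}. Both are pure. Their constituents in different degrees have different weights and cannot cancel, so the two complexes have the same constituents. It follows that every geometric constituent of $C_d$ is $\cF^{(d)}[d]$.

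Pure perverse sheaves are geometrically semisimple \cite[5.3.8]{bbd}. Hence
$${}^pH^{i+d}(C_d)=\cF^{(d)}[d]\otimes W_i,$$
where $W_i$ is a Frobenius module of weight $i$. Put $b_\nu=\sum_i(-1)^i\Tr(\Fr^\nu|W_i)$. By (\ref{moment}) the trace function of $\cF^{(d)}$ is not identically zero over $\F_{q^\nu}$ when $\nu$ is large. For such $\nu$, Theorem \ref{count} gives $b_\nu\overline{b_\nu}=q^{\nu w_d}$.

Replace $q$ by a power, so that the group $\Lambda\subset\C^\times$ generated by $q$, the eigenvalues on the $W_i$ and their conjugates is torsion free. Geometric progressions with distinct ratios are linearly independent. So the signed formal sum of the eigenvalues is a unit in the Laurent polynomial ring $\Z[\Lambda]$, and it must consist of a single term with coefficient $\pm1$. There is again no cancellation between different $i$. We conclude that $W_{w_d}$ has dimension one and that the other $W_i$ vanish.
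\end{proof}

\begin{proof}{ of Theorem \ref{main}}
Let $k=\overline{\F}_p$. Choose $q$ such that the $s_i$ are rational and $(q-1)\alpha_{ij}\in\Z$. The Frobenius conjugate of $\cF$ has the same local monodromy as $\cF$, so the two are isomorphic by rigidity \cite[Ch.~5]{rls}. Hence $\cF$ has a model over $\F_q$ with determinant of finite order \cite[\S1.3]{weil2}. The theorem is now the case $d=1$ of Proposition \ref{sheaf}.

Let $k=\C$, and let $N$ be the common denominator of the exponents. By \cite[Ch.~8, 9]{rls} there is a finitely generated ring $B\subset\C$, containing $1/N\ell$ and the $N$-th roots of unity, such that $\cF$ extends to a lisse sheaf on $U_B$. Its geometric fibres are irreducible, tame and rigid, with the same local data. Enlarge $B$ so that $E_0$ and $E_1$ are defined over it, and so that their modules of morphisms are free and commute with base change. We may also assume that each endomorphism algebra is the sum of $B$ and a nilpotent ideal. Then all geometric fibres of $E_0$ and $E_1$ are indecomposable, and Definition \ref{variety} commutes with reduction.

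Form $R\delta_!\cL$ on $U_B$. Its cohomology sheaves in degrees other than $w$ are constructible and vanish over every closed point of $\operatorname{Spec}B$. So they are zero. Let $\mathcal G$ be the remaining one and let $g:U_B\to\operatorname{Spec}B$ be the structure map. By generic base change we may assume that $g_*(\cF^\vee\otimes\mathcal G)$ commutes with passage to fibres. The evaluation map
$$g^*g_*(\cF^\vee\otimes\mathcal G)\otimes\cF\longrightarrow\mathcal G$$
is then an isomorphism on every closed fibre, hence everywhere. Restriction to $U_\C$ and comparison with singular cohomology complete the proof.
\end{proof}

\section{Sums over $GL_n$}
We now prove Theorem \ref{allq} by descent from an extension of $\F_q$ over which the previous section applies. For this we need the sheaf which underlies $R_i$.

Over $\overline{\F}_q$, let $\widetilde G_i$ be the variety of pairs consisting of an element $g\in GL_n$ and a $g$-stable flag of type $(m_{i1},m_{i2},\ldots)$. The determinants of $g$ on the quotients, with the exponents $\alpha_{ij}$, define a Kummer sheaf on $\widetilde G_i$. Let $K_i$ be its direct image on $GL_n$. The map $\widetilde G_i\to GL_n$ is small, so $K_i$ is, up to a shift, the intermediate extension of its restriction to the regular semisimple elements. For such an element a stable flag is the same as a decomposition into stable subspaces of dimensions $m_{ij}$. If we let Frobenius permute these subspaces according to $\sigma_i$, the Kummer sheaf descends. This gives $K_i$ an $\F_q$-structure, which becomes the obvious one over a field $\F_{q^\nu}$ with $(q^\nu-1)\alpha_{ij}\in\Z$ for all $i,j$.

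\begin{theorem}[Lusztig \cite{lusztig}]\label{lusztig}
The trace function of $K_i$ on $GL_n(\F_q)$ is $R_i$.
\end{theorem}

For a maximal torus this holds without restriction on $q$. The statement for a linear character of a Levi subgroup follows, because both sides are averages of the torus case over the Weyl group of that subgroup.
\medskip

\begin{proof}{ of Theorem \ref{allq}}
Let $X$ be the variety of $n\times n$ matrices of binary forms of degree $h$ which are invertible at all $s_i$. The group $\Gamma=\Gm\times PGL_n$ acts on $X$ by scaling and conjugation, and $|\Gamma(\F_q)|=|GL_n(\F_q)|$. Let $M$ be the tensor product of the pull-backs of the $K_i$ under the maps $\varphi\mapsto\varphi(s_i)$. Each $K_i$ is equivariant for conjugation, and under scalars it transforms by a Kummer sheaf. These structures are defined over $\F_q$, since $K_i$ is a shifted perverse sheaf and the groups are connected. The product of the $r$ Kummer sheaves is trivial, so $M$ descends to $[X/\Gamma]$.

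Let $C$ be the direct image with compact supports of $M$ under the map $[X/\Gamma]\to U^{(d)}$. By Theorem \ref{lusztig} and the trace formula for stacks \cite{sun}, the trace of Frobenius on $C$ at $D$ is the left-hand side of Theorem \ref{allq}.

We compute $C$ over $\F_{q^\nu}$. By proper base change it is the direct image of $f^*\cL_T$ from the stack of pairs $(E,\varphi)$ modulo $\Gamma$. Here $E$ is a parabolic structure of type $\mathbf m$ on $\cO^n$, and $\varphi\in X$ is a morphism $E\to E\otimes\cO(h)$.

Suppose first that $E$ is decomposable. The group $\Gm$ of Lemma \ref{torus} acts by composition on the morphisms $\varphi$ with a given divisor, and it multiplies $f^*\cL_T$ by a non-trivial Kummer sheaf. So the cohomology of this fibre vanishes.

The indecomposable $E$ form one orbit of $PGL_n$, whose stabilizer $H=\Aut(E_0)/\Gm$ is unipotent of dimension $e_0-1$. Since $E_0\otimes\cO(h)=E_d$, this orbit contributes the stack $[V^{(d)}/H]$. Therefore
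$$C\cong C_d[2e_0-2](e_0-1)$$
over $\F_{q^\nu}$. We have $e_d=e_0$. By Proposition \ref{sheaf}, $C$ is a single copy of $\cF^{(d)}$, placed in degree $d(n-1)$ and twisted to that weight.

This sheaf is geometrically irreducible, so two $\F_q$-structures on it differ by a constant twist. The weight of the twist can be read off over $\F_{q^\nu}$. Hence the trace of Frobenius on $C$ at $D$ is $a(D)$ times a constant of absolute value $q^{d(n-1)/2}$.
\end{proof}

\section{Some other pencils}
Equation (\ref{rigid}) says that the stack of parabolic bundles of type $\mathbf m$ has dimension $-1$. So $E_d$ is the generic bundle of its degree exactly when $e_d=1$. This was the case for hypergeometric functions, but in general the flags have to be put in special position. We illustrate this with the Jordan--Pochhammer type.

Let $n\ge2$, take finite points $s_0,\ldots,s_n$, and let the type be $(n-1,1)$ at each of them. Every flag is then a line. For $E_0$ take $k^{n+1}/(1,\ldots,1)$ with the images of the coordinate axes. For $E_1$ take $\cO(1)\oplus\cO^{n-1}$ with the lines through
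$$(s_i^n;\,1,s_i,\ldots,s_i^{n-2}).$$
An endomorphism of $E_1$ is a scalar plus a map $\cO^{n-1}\to\cO(1)$ which kills the vector $(1,z,\ldots,z^{n-2})$. So $E_1$ is indecomposable and $e_1=n-1$, whereas $e_0=1$.

Put $P(z)=\prod_i(z-s_i)$. Let $\lambda_i=f_{i2}(\varphi)$ be the factor by which a morphism acts on the $i$-th line. The last $n-1$ rows of $\varphi$ exist precisely when $\sum_i\lambda_is_i^l=0$ for $0\le l\le n-2$. Up to scaling this gives $\lambda_i=(s_i-y)/P'(s_i)$ with $y\in\P^1$, and we take $y$ finite. The first row of $\varphi$ has entries $\lambda_is_i^n+(z-s_i)\rho_i$, where
$$\sum_i\rho_i=0,\qquad\sum_is_i\rho_i=\sum_i\lambda_is_i^n.$$
The other rows kill the vector with entries $1/(s_i-y)$. Expanding along the first row we find, up to a constant,
$$\det\varphi(z)=P(y)\Bigl(1+(z-y)\sum_i\frac{\rho_i}{s_i-y}\Bigr).$$
The condition $\det\varphi(t)=0$ is one more linear equation for the $\rho_i$, and it gives $\det\varphi(z)=P(y)(z-t)/(y-t)$. So $V_t$ is fibred in affine spaces of dimension $n-2$ over the $y$-line with the points $s_i$ and $t$ removed. If $\sigma=\sum_i\alpha_{i1}$, then $\cL$ is the pull-back of
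$$(y-t)^{-\sigma}\prod_i(t-s_i)^{\alpha_{i1}}(y-s_i)^{\sigma+\alpha_{i2}-\alpha_{i1}}.$$
This is Pochhammer's integrand. Its cohomology has dimension $n$ and lies in degree $1+2(n-2)=n+e_0+e_1-3$, as Theorem \ref{main} requires.

Finally, nothing in Sections \ref{traces} and \ref{proofmain} uses that the first bundle has degree $0$. Theorems \ref{main} and \ref{count} hold, with the same proofs, for every pair $E_b,E_{b+d}$ and every ordering of the exponents. A rigid local system therefore has several pencils. As the example shows, division by the unipotent automorphisms may lower their dimension considerably.

\end{document}
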